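\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\cFl}{\check{\mathcal{F}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}

\title{On the fundamental group of Rapoport-Zink spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

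\begin{abstract}
We prove a congruence subgroup property for basic Rapoport-Zink spaces, and more generally for basic local Shimura varieties, attached to quasi-split groups with absolutely almost simple and simply connected derived group. If the flag variety is not a projective space, then every Galois covering of degree prime to $p$, at any level, is a level covering. We also show that the derived group of self-quasi-isogenies acts trivially on the torsion cohomology in an explicit range of degrees. The main tool is an Artin vanishing theorem for local systems of infinite rank.
\end{abstract}

\section{Introduction}
Rapoport-Zink spaces \cite{RZ} and local Shimura varieties \cite{RV}, \cite{SW} are the $p$-adic counterparts of Hermitian symmetric domains. A Hermitian symmetric domain is contractible. Its $p$-adic counterpart carries a tower of finite \'etale coverings defined by level structures. We ask whether it has any other coverings. This is the local form of the congruence subgroup problem.

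Let $F$ be a finite extension of $\Q_p$ and $(\bG,b,\mu)$ a local Shimura datum over $F$, with $b$ basic and $\mu$ non-central. Let $\bJ$ be the $\sigma$-centralizer of $b$. Throughout the paper we assume that
\begin{quote}
$\bG$ is quasi-split, and $\bG^{\der}$ is simply connected and absolutely almost simple.
\end{quote}
Put $G=\bG^{\der}(F)$ and $J=\bJ^{\der}(F)$. A geometric connected component of the tower is a system $\{M_K\}$ of smooth analytic spaces of dimension $d$, indexed by the compact open subgroups $K$ of $G$. The group $J$ acts on each $M_K$, and $M_K$ is \'etale over the flag variety $\Fl$ of type $\mu$.

Two kinds of general results are known on the topology of $M_K$. The first is finiteness. Mieda \cite{Mi}, extending work of Fargues, showed that the irreducible components of the reduced locus of a Rapoport-Zink space fall into finitely many orbits under self-quasi-isogenies, and deduced that the cohomology at each level is finitely generated. Both statements now hold for all data \cite{HV}, \cite{FS}. The second is the determination of $\pi_0$, which began with de Jong \cite{dJ} and Chen \cite{Ch} and was completed in \cite{GLX}, \cite{GL}. We know of no comparable result on $\pi_1$. The closest ones are de Jong's study of the monodromy of the Lubin-Tate tower \cite{dJ} and Orlik's computation of the fundamental groups of period domains over finite fields \cite{Or}. Our main theorem determines $\pi_1$ away from $p$.

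\begin{thm}[Theorem \ref{thm:main}, Corollary \ref{cor:pi1}]\label{thm:A}
Assume that $\Fl$ is not a projective space. Then every connected finite \'etale Galois covering of $M_K$ of degree prime to $p$ is isomorphic to $M_{K'}$ for an open normal subgroup $K'$ of $K$. In particular, $M_K$ has no non-trivial such covering if $K$ is a pro-$p$ group.
\end{thm}

The theorem applies to isoclinic $p$-divisible groups of height $n$ and dimension $a$ with $2\le a\le n-2$, to the supersingular space for $\GSp_{2g}$ with $g\ge2$, and to quasi-split unitary groups of signature $(a,n-a)$ with $2\le a\le n-2$. It also covers spinor groups and the data of types $E_6$ and $E_7$. The group may be ramified, and $p$ may be $2$. The conclusion is false for the Lubin-Tate tower (Remark \ref{rem:LT}). Thus, as for arithmetic groups, the property holds in rank at least two and can fail in rank one.

The method also gives information in higher degrees. Let $r$ be the distance in the affine Dynkin diagram of $\bG_{\overline F}$ between the affine node and the node of $\mu$. We have $r=1$ exactly when $\Fl$ is a projective space. Let $c$ be the minimum of $\langle2\rho,\nu_{b'}\rangle$ over the non-basic classes $b'\in B(\bG^{\der})$.

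\begin{thm}[Theorem \ref{thm:coh}]\label{thm:B}
Let $\ell\neq p$ be a prime, and assume that $2\le i+1\le\min\{r,2c/3\}$. Then $J$ acts trivially on $H_c^{2d-i}(M_K,\Z/\ell^n\Z)$ for all $K$ and $n$. This group is finite if $K$ is a pro-$p$ group.
\end{thm}

For $\GL_n$ the range is $1\le i<\min\{a,n-a\}$. For $\GSp_{2g}$ with $g\ge 2$ it is $1\le i\le(2g-1)/3$.

We do not treat coverings of degree divisible by $p$, nor non-basic $b$. We do not know whether Theorem \ref{thm:A} holds for the former.

The proof uses neither integral models nor global Shimura varieties. The space $M$ at infinite level has two period maps, $\pi\colon M\to\Fl$ and $\check\pi\colon M\to\cFl$, which are torsors over their images under $G$ and $J$ respectively. When $r\ge2$, we construct maps
\[
\pi^{-1}(L)\times\check\pi^{-1}(\check L)\longrightarrow M
\]
for suitable lines $L\subset\Fl$ and $\check L\subset\cFl$. They are analogues of the polydiscs in a Hermitian symmetric domain. Away from $p$, they force the loops in $L$ to commute with the loops in $\check L$. We then show that a general line $L$ detects a given covering, and that the lines $\check L$ together detect all coverings. Hence the congruence kernel is central. We exclude the metaplectic extension by comparison with the Lubin-Tate tower of height two. Deducing centrality from commuting subgroups is a classical idea in the congruence subgroup problem (see \cite{PRp}), and our use of moving rational curves is modelled on \cite{Ko}.

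The main difficulty is the assertion on $L$. It is a Lefschetz theorem for the period map $M_K\to\Fl$, which has infinite degree and is usually not surjective. We obtain it from an Artin vanishing theorem for local systems of infinite rank (Theorem \ref{thm:artin}), proved by a non-archimedean version of the bumping method of Andreotti and Grauert \cite{AG}.

Section \ref{sec:lsv} states the main theorem and constructs the maps above. Section \ref{sec:lef} proves the Lefschetz theorem, and Section \ref{sec:proof} the main theorem. Section \ref{sec:app} contains the applications.

\medbreak
\noindent{\bfseries Notation}\quad
We fix a complete algebraically closed extension $C$ of $F$. Analytic spaces are separated Berkovich spaces over $C$, and smooth morphisms have no boundary. We regard analytic spaces as diamonds when necessary. A geometric point has values in a complete algebraically closed extension of $C$. The letter $\ell$ denotes a prime different from $p$, and $\Lambda=\Z/\ell^n\Z$.

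Connected components and compactly supported cohomology with coefficients in $\Lambda$ do not change when $C$ is enlarged. We therefore assume that $|C^\times|=\mathbb{R}_{>0}$. For a point $x$ of an analytic space, $\delta(x)$ is the transcendence degree of the residue field of $\mathcal H(x)$ over that of $C$.

\section{Local Shimura varieties}\label{sec:lsv}
\subsection{Statement of the main theorem}
We refer to \cite[Lectures 23, 24]{SW} and \cite{FS}. Let $\mathcal E_1$ and $\mathcal E_b$ be the $\bG$-bundles on the Fargues-Fontaine curve attached to $1$ and $b$. Write $\Xi_1$ and $\Xi_b$ for their completions at the point $\infty$ given by $C$. We view them as lattices, that is, as points of $\BdR^+$-affine Grassmannians.

The local Shimura variety at infinite level classifies isomorphisms $x\colon\mathcal E_1\to\mathcal E_b$ away from $\infty$ which are meromorphic of type $\mu$ at $\infty$. It maps to the corresponding space for $\bG/\bG^{\der}$, which is a torsor under $(\bG/\bG^{\der})(F)$. Let $M$ be a fiber of this map. The group $G\times J$ acts on $M$, and we put $M_K=K\backslash M$.

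The period maps are
\[
\pi\colon M\to\Fl,\quad x\mapsto x(\Xi_1),\qquad\qquad
\check\pi\colon M\to\cFl,\quad x\mapsto x^{-1}(\Xi_b).
\]
Here $\Fl$ and $\cFl$ are flag varieties of dimension $d$ for $\bJ_C$ and $\bG_C$ respectively. The images $\Fl^a$ and $\cFl^a$ are open. The map $\pi$ is a $G$-torsor over $\Fl^a$, and $\check\pi$ is a $J$-torsor over $\cFl^a$. We use the following known facts. By the duality of towers, (a) and (c) also hold for $\check\pi$.

\begin{enumerate}
\item[(a)] The map $M_K\to\Fl^a$ is a \emph{covering space} in the sense of \cite{dJ}: over a neighborhood of each point, it is a disjoint union of finite \'etale coverings. Hence so is $W\to\Fl^a$ for every finite \'etale covering $W$ of $M_K$.

\item[(b)] We have $\delta\le d-c$ on $\Fl\setminus\Fl^a$ and $\delta\le d-1$ on $\cFl\setminus\cFl^a$. Indeed, these sets are unions of Newton strata for non-basic classes $b'$, and such a stratum has dimension $d-\langle2\rho,\nu_{b'}\rangle$ (\cite[\S4.2]{CS}, \cite[\S5]{CFS}).

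\item[(c)] Put $\mathfrak g=\Lie G$. For $x\in M(C)$, there is an injective linear map
\[
\theta_x\colon T_{\pi(x)}\Fl\longrightarrow\mathfrak g\otimes_FC\subset\mathfrak g\otimes_{\Q_p}C
\]
whose image is the nilradical $\mathfrak n_{\check\pi(x)}$ of the stabilizer of $\check\pi(x)$, with the following property. Suppose that, over a disc through $\pi(x)$ with tangent vector $v$, the torsor $\pi$ has a reduction containing $x$ to a compact subgroup $H$. Then $\theta_x(v)\in\Lie H\otimes_{\Q_p}C$. This is the geometric Sen map. See \cite{RC} for its construction and functoriality, and \cite{DRC} for its computation on local Shimura varieties.
\end{enumerate}

\begin{thm}\label{thm:main}
Assume that $r\ge2$. Let $Q$ be a finite group of order prime to $p$. Then every $Q$-torsor over $M_K$ becomes trivial over $M_{K'}$ for some open subgroup $K'$ of $K$.
\end{thm}

\begin{rem}\label{rem:LT}
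The Lubin-Tate space of height $n\ge2$ with Iwahori level is defined in the open unit polydisc by the equation $x_1\cdots x_n=\varpi$. The $\ell^m$-th roots of $x_1$ give connected cyclic coverings of unbounded degree. Almost none of them is a level covering, since $K$ has an open pro-$p$ subgroup.
\end{rem}

From now on we assume that $r\ge2$.

\begin{lem}\label{lem:c}
We have $c\ge3$.
\end{lem}

\begin{proof}
The types $A_1$ and $A_2$ are excluded, so the fundamental weights of $\bG^{\der}$ fall into at least two Galois orbits. Let $\omega_1,\dots,\omega_m$ be the sums over these orbits, so that $\rho=\sum_j\omega_j$. Let $\nu\neq0$ be a dominant Newton point. All $\langle\omega_j,\nu\rangle$ are positive, since the root system is irreducible. At least one $\omega_j$ is a rational character of the centralizer of $\nu$, and then $\langle\omega_j,\nu\rangle$ is an integer. Thus the integer $\langle2\rho,\nu\rangle$ exceeds $2$.
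\end{proof}

By inspecting Newton polygons one finds $c=n$ for $\GL_n$ and $c=g+1$ for $\GSp_{2g}$.

\subsection{Products inside $M$}
For a Borel subgroup $B$ of $\bJ_C$, let $X_k(B)\subset\Fl$ be the union of the $B$-orbits of dimension at most $k$. Then $X_0(B)$ is a point and $X_1(B)\cong\PP^1$. We call the curves $X_1(B)$ \emph{lines}. We define $\check X_k(\check B)\subset\cFl$ in the same way for a Borel subgroup $\check B$ of $\bG_C$.

Let $x$ be a point of $M$ and $B$ a Borel subgroup fixing $\pi(x)$. The inverse image of $B$ in the stabilizer of $\Xi_b$ is an Iwahori subgroup of the loop group, and it also fixes $x(\Xi_1)$. Transporting it by $x$, we get a Borel subgroup $\check B$ fixing $\check\pi(x)$. If $\mathcal B$ and $\check{\mathcal B}$ denote the varieties of Borel subgroups, this gives an identification
\[
\T:=M\times_{\Fl}\mathcal B=M\times_{\cFl}\check{\mathcal B}.
\]
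We write points of $\T$ as $\tau=(x,B,\check B)$, and give $\T(C)$ the topology induced by $|\T|$. The projections from $\T(C)$ to $\mathcal B(C)$ and $\check{\mathcal B}(C)$ are continuous and open, since they come from torsors over open subspaces.

\begin{prop}\label{prop:product}
Let $(x,B,\check B)\in\T(C)$ and $k<r$. The formula $m(u,v)=v\circ x^{-1}\circ u$ defines a map
\[
m\colon\pi^{-1}(X_k(B))\times\check\pi^{-1}(\check X_1(\check B))\longrightarrow M.
\]
It satisfies $m(u,x)=u$, $m(x,v)=v$ and $m(\gamma u,jv)=\gamma j\,m(u,v)$ for $\gamma\in G$ and $j\in J$.
\end{prop}

\begin{proof}
The only point to check is that $m(u,v)$ has type $\mu$. We may do so on geometric points. Use $x$ to regard all lattices as lattices in $\mathcal E_b$. We must show that every pair in $X_k(B)\times\check X_1(\check B)$ has the same relative position as $(\Xi_1,\Xi_b)$.

Let $I$ be the Iwahori subgroup attached to $B$. Among the simple affine reflections, let $s_0$ be the one which moves $\Xi_b$ and $s_1$ the one which moves $\Xi_1$. Their nodes are at distance $r$. The group $P=I\cup Is_0I$ fixes $\Xi_1$, and $\check X_1(\check B)=P\,\Xi_b$.

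The variety $X_k(B)$ is a union of cells $Iw\,\Xi_1$, where $w$ has length at most $k$ and has no right descent other than $s_1$. If $w\neq1$, its support is connected and contains $s_1$. So the support lies within distance $k-1\le r-2$ of $s_1$, and its elements commute with $s_0$ and differ from it. Hence $P\cdot IwI=IwI\cdot P$, and $X_k(B)$ is stable under $P$. For $z\in X_k(B)$ and $h\in P$, the pair $(z,h\Xi_b)$ is a translate of $(h^{-1}z,\Xi_b)$, and $h^{-1}z$ lies in $\Fl$.
\end{proof}

\section{A Lefschetz theorem for covering spaces}\label{sec:lef}
\subsection{Preliminaries}
The connectedness argument in the first lemma is the one used in \cite{Ha} and \cite{GL}.

\begin{lem}\label{lem:dim}
Let $Z$ be a closed subset of an analytic space $X$, and assume that $\delta\le e$ on $Z$. Then $H_c^i(Z,\mathcal G)=0$ for every $i>2e$ and every sheaf $\mathcal G$ of $\Lambda$-modules. If $X$ is smooth and connected of dimension $m>e$, then $X\setminus Z$ is connected.
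\end{lem}

\begin{proof}
For the first assertion we may assume that $Z$ is compact. The corresponding spatial diamond has Krull dimension at most $e$, because the specializations of $x\in Z$ are given by valuations of the residue field of $\mathcal H(x)$ over that of $C$. The value group of $\mathcal H(x)$ is divisible, so its Galois group has $\ell$-cohomological dimension at most $\delta(x)$. Now apply \cite[Proposition 21.11]{Sch}.

It follows that $H_c^{2m}(X\setminus Z,\Lambda)\to H_c^{2m}(X,\Lambda)$ is bijective. These modules are free on the sets of connected components.
\end{proof}

In particular $\Fl^a$ and $\cFl^a$ are connected.

\begin{lem}\label{lem:open}
Let $q\colon T\to S$ be a smooth morphism of relative dimension $1$, with sections $\sigma$ and $\sigma'$.
\begin{enumerate}
\item[i)] The set of points of $S$ at which $\sigma$ and $\sigma'$ lie in the same connected component of the geometric fiber is open.
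\item[ii)] The union $T^\sigma$ of the connected components of the fibers which meet $\sigma$ is open in $T$.
\end{enumerate}
\end{lem}

\begin{proof}
By base change and Poincar\'e duality \cite[\S5.3, \S7.3]{Be}, the stalk of $R^2q_!\Lambda(1)$ at a geometric point is free on the components of the fiber. The cycle class of $\sigma$ is a global section of this sheaf, whose germ is the class of the component meeting $\sigma$. Two sections of a sheaf agree on an open set, which gives i). For ii), apply i) to $T\times_ST\to T$, with the diagonal and the pull-back of $\sigma$.
\end{proof}

The next lemma is the essential use of the assumption on the order of $Q$.

\begin{lem}\label{lem:rigid}
Let $A$ be a connected smooth curve, $S$ a locally spatial diamond over $C$, $Q$ a finite group of order prime to $p$, and $Y$ a $Q$-torsor over $A\times S$.
\begin{enumerate}
\item[i)] If no locally constant function on $S$ separates $s,s'\in S(C)$, then the torsors $Y_s$ and $Y_{s'}$ over $A$ are isomorphic.
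\item[ii)] Assume that $S$ is connected, that $Q$ has trivial center, and that $Y_s$ is connected for some $s\in S(C)$. Then $Y$ is trivial over $\{a\}\times S$ for every $a\in A(C)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A_0\subset A$ be a connected compact analytic domain. We first show that a $Q$-torsor over $A_{0,C'}$ descends to $A_0$, for every complete algebraically closed extension $C'$ of $C$. The curve $A_0$ is proper or affinoid, so it is the complement of finitely many open discs in a smooth projective curve $\overline A$ over $C$ \cite{vdP}. The torsor extends to a neighborhood of $A_{0,C'}$. Over thin annuli at the ends of the discs it is of Kummer type \cite[Theorem 6.3.5]{Be}. So it extends to a finite covering of $\overline A_{C'}$ ramified only at $C$-rational centers of the discs. Such a covering is algebraic and descends to $C$.

Finite \'etale coverings are compatible with cofiltered limits \cite[Proposition 11.23]{Sch}. Therefore $Y|_{A_0\times S}$ is, \'etale locally on $S$, pulled back from $A_0$. In particular the isomorphism class of $Y_s|_{A_0}$ is a locally constant function on $S$.

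In i), the set of isomorphisms between $Y_s|_{A_0}$ and $Y_{s'}|_{A_0}$ is thus finite and non-empty for each $A_0$. So is its projective limit over $A_0$. In ii), choose $A_0\ni a$ such that $Y_s|_{A_0}$ is connected. This torsor has no non-trivial automorphism. Hence the local isomorphisms between $Y|_{A_0\times S}$ and $Y_s|_{A_0}\times S$ glue.
\end{proof}

\subsection{Artin vanishing in infinite rank}
By a finite local system we mean a locally constant sheaf of finite $\Lambda$-modules.

\begin{lem}\label{lem:runge}
Let $D'$ be an affinoid space of dimension at most $m$, $D\subset D'$ a Weierstrass domain, and $\mathcal L$ a finite local system on $D'$. Then $H^i(D',\mathcal L)=0$ for $i>m$, and $H^m(D',\mathcal L)\to H^m(D,\mathcal L)$ is surjective.
\end{lem}

\begin{proof}
Let $\mathfrak X$ be an affine formal model of an affinoid space of dimension at most $m$. We use two facts on the nearby cycles $\Psi$ of a finite local system. First, $\Psi$ is constructible and lies in perverse degrees $\le m$ on the special fiber $\mathfrak X_s$ \cite[Theorem 4.2]{BH}. Second, for a closed subset $Z\subset\mathfrak X_s$, the cohomology of the open tube of $Z$ is $H^*(Z,\Psi|_Z)$ \cite[\S3]{Hu}.

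By Artin's theorem for the affine scheme $\mathfrak X_s$, the cohomology of the affinoid is finite and vanishes above degree $m$. Let $j$ be the inclusion of the complement of $Z$. Then $j_!j^*\Psi$ also lies in perverse degrees $\le m$, so its $H^{m+1}$ vanishes. Thus restriction to the tube of $Z$ is surjective in degree $m$.

It remains to prove the surjectivity. By induction we may assume that $D=D_1$, where $D_t=\{|f|\le t\}\subset D'$ for one function $f$. Consider the set of $t\ge1$ for which $H^m(D_t,\mathcal L)\to H^m(D_1,\mathcal L)$ is surjective. It is an interval containing $1$. It is open in $[1,\infty)$, since $H^m(D_t,\mathcal L)=\varinjlim_{s>t}H^m(D_s,\mathcal L)$ and the groups are finite.

Suppose that it contains all $s<t$. By finiteness,
\[
H^m(\{|f|<t\},\mathcal L)=\varprojlim_{s<t}H^m(D_s,\mathcal L)
\]
surjects onto $H^m(D_1,\mathcal L)$. The set $\{|f|<t\}$ is the tube of a closed subset for a suitable affine model of $D_t$. So $t$ belongs to the interval too. Hence the interval is $[1,\infty)$, and $D_t=D'$ for large $t$.
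\end{proof}

\begin{thm}\label{thm:artin}
Let $U$ be an affinoid space of dimension at most $m$, and $\mathcal G$ a sheaf of $\Lambda$-modules on $U$. Assume that each point of $U$ has a neighborhood on which $\mathcal G$ is a direct sum of finite local systems. Then $H^i(U,\mathcal G)=0$ for $i>m$.
\end{thm}

\begin{proof}
Let $\mathcal P$ be the set of functions $\log\max_j|f_j|$ on $U$, where the $f_j$ are finitely many elements generating the unit ideal of $\mathcal O(U)$. It contains the constants and is stable under sums and maxima. Hence the group $\mathcal P-\mathcal P$ is stable under maxima and minima. The sublevel sets of an element of $\mathcal P$ are Weierstrass domains.

A point of $U$ has a basis of neighborhoods defined by finitely many inequalities $|f_j|<a_j$ and $|g_j|>b_j$, with $a_j,b_j>0$. For small $\varepsilon>0$, the function
\[
\max\Bigl\{0,\ \min_j\bigl\{\log a_j-\log\max(|f_j|,\varepsilon),\ \log\max(|g_j|,\varepsilon)-\log b_j\bigr\}\Bigr\}
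\]
lies in $\mathcal P-\mathcal P$ and is positive exactly on this neighborhood. By compactness we obtain affinoid domains $U_1,\dots,U_N$, non-negative functions $\sigma_1,\dots,\sigma_N\in\mathcal P-\mathcal P$ and a number $\kappa>0$ with the following properties: $\mathcal G|_{U_a}$ is a direct sum of finite local systems, $\sigma_a$ vanishes outside $U_a$, and $\max_a\sigma_a\ge\kappa$.

Put $\eta_0=0$ and $\eta_a=\min\{\kappa,\max(\sigma_1,\dots,\sigma_a)\}$, so that $\eta_N=\kappa$. Write $\eta_a=\eta_a^+-\eta_a^-$ with $\eta_a^\pm\in\mathcal P$, and put $\varphi=\sum_a\eta_a^+$. Then every $\varphi-\eta_a$ lies in $\mathcal P$. Consider the Weierstrass domains
\[
D_{e,a}=\{\varphi-\eta_a\le e\kappa\}\qquad(e\in\Z,\ 0\le a\le N).
\]
They increase with $a$, and $D_{e,N}=D_{e+1,0}$. As $\varphi$ is bounded, they form a finite chain from $\varnothing$ to $U$.

Two consecutive members $D=D_{e,a-1}$ and $D'=D_{e,a}$ agree outside $U_a$. So $D'=D\cup(D'\cap U_a)$, and $D\cap U_a$ is a Weierstrass domain in $D'\cap U_a$. The cohomology of an affinoid commutes with direct sums. Therefore Lemma \ref{lem:runge} applies to $\mathcal G$ on this pair. The Mayer-Vietoris sequence now gives $H^i(D',\mathcal G)\cong H^i(D,\mathcal G)$ for $i>m$, and the theorem follows by induction along the chain.
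\end{proof}

\subsection{Neighborhoods of Schubert varieties}

\begin{lem}\label{lem:generic}
If $k<c$, the set of $B\in\mathcal B(C)$ with $X_k(B)\subset\Fl^a$ is open and dense.
\end{lem}

\begin{proof}
The incidence variety $\{(B,z)\mid z\in X_k(B)\}$ is proper over $\mathcal B$, and its fibers over $\Fl$ have dimension $\dim\mathcal B+k-d$. By (b), the locus where $X_k(B)\not\subset\Fl^a$ is a closed subset of $\mathcal B$ on which $\delta\le\dim\mathcal B+k-c$. It cannot contain a polydisc of dimension $\dim\mathcal B$.
\end{proof}

\begin{thm}\label{thm:lefschetz}
Let $k<d$ satisfy $3(k+1)\le2c$. Let $B\in\mathcal B(C)$ satisfy $X_k(B)\subset\Fl^a$, and let $f\colon W\to\Fl^a$ be a covering space. Then $X_k(B)$ has a basis of open neighborhoods $N$ for which
\[
H_c^{2d-i}(W|_N,\Lambda)\longrightarrow H_c^{2d-i}(W,\Lambda)
\]
is surjective for $i\le k$ and bijective for $i<k$. In particular, if $k=1$, then $\pi_0(W|_N)\to\pi_0(W)$ is bijective.
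\end{thm}

By Lemma \ref{lem:c}, the value $k=1$ is always allowed.

\begin{proof}
Embed $\Fl$ equivariantly in a projective space, with homogeneous coordinates $z_j$. For each Schubert cell, indexed by $w$, there is an extremal weight coordinate $p_w$. It has no zero on that cell, and it vanishes on all other cells of the same or smaller dimension. Let $s_a$ be the sum of the $p_w$ over the cells of dimension $a$. Then $X_k(B)$ is the common zero set of $s_{k+1},\dots,s_d$. The sets
\[
N=\Bigl\{\max_{a>k}|s_a|<\varepsilon\max_j|z_j|\Bigr\}
\]
form a basis of neighborhoods of $X_k(B)$. We take $\varepsilon$ so small that $N\subset\Fl^a$.

Let $\mathcal G$ be the extension by zero of $f_!\Lambda$ to $\Fl$. It suffices to show that $H^a(\Fl\setminus N,\mathcal G)=0$ for $a\ge2d-k$. Consider the map of compact analytic spaces
\[
q=(s_{k+1}:\dots:s_d)\colon\Fl\setminus N\longrightarrow\PP^{d-k-1}.
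\]
The stalks of $R^bq_*\mathcal G$ are the cohomology groups of the geometric fibers \cite[Theorem 5.3.1]{Be}. On a given fiber, choose $a$ with $|s_a|$ maximal. The functions $z_j/s_a$ embed the fiber as a closed subspace of the polydisc of radius $1/\varepsilon$, so it is affinoid. The closure of the corresponding algebraic fiber meets the hyperplane $s_a=0$ inside $X_k(B)$. Hence the fiber has dimension at most $k+1$, and $R^bq_*\mathcal G=0$ for $b>2(k+1)$.

Put $Z=q(\Fl\setminus\Fl^a)$. It is compact, and $\delta\le d-c$ on it. Theorem \ref{thm:artin} applies to the fibers over the complement of $Z$. So $R^bq_*\mathcal G$ is supported on $Z$ for $b>k+1$. In the Leray spectral sequence, the non-zero terms with $b\le k+1$ have total degree at most
\[
2(d-k-1)+(k+1)=2d-k-1.
\]
By Lemma \ref{lem:dim}, the others have total degree at most $2(d-c)+2(k+1)\le2d-k-1$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
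\subsection{Monodromy along lines}
Let $\tau=(x,B,\check B)$ be a geometric point of $\T$. Write $V_\tau$ for the connected component of $\pi(x)$ in $X_1(B)\cap\Fl^a$. Let $\Mon_G(\tau)$ be the set of $\gamma\in G$ such that no locally constant function on $\pi^{-1}(V_\tau)$ separates $x$ from $\gamma x$. It is a closed subgroup of $G$. We define $\check V_\tau\subset\cFl^a$ and $\Mon_J(\tau)\subset J$ in the same way.

\begin{lem}\label{lem:mon}
The following assertions hold for $G$, and likewise for $J$.
\begin{enumerate}
\item[i)] The images of $x$ and $\gamma x$ lie in the same component of $M_K|_{V_\tau}$ if and only if $\Mon_G(\tau)$ meets $K\gamma$. This is an open condition on $\tau$.
\item[ii)] Let $H$ be either $G$ or an open pro-$p$ subgroup. Then $\Mon_G(\tau)\supset H$ is an open condition on $\tau$.
\item[iii)] The group $\Mon_G(\tau)$ is open for all $\tau$ in a dense subset of $\T(C)$.
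\end{enumerate}
\end{lem}

Here a condition is open if, whenever it holds at $\tau$, it holds at all geometric points over a neighborhood of the image of $\tau$ in some quotient $K'\backslash\T$.

\begin{proof}
i) The ``if'' part is clear. Conversely, join the two images by a finite chain of connected affinoids. The inverse image in $M$ of such an affinoid is profinite \'etale over it, so each of its connected components surjects onto the affinoid. We can therefore lift the chain to a chain of connected sets from $x$ to a point of $K\gamma x$. For $K'=K\cap\gamma^{-1}K\gamma$, the images of $x$ and $\gamma x$ are two sections of a smooth family of curves over $K'\backslash\T$. So the openness follows from Lemma \ref{lem:open}.

ii) An open pro-$p$ subgroup has an open Frattini subgroup, and $G$ is generated by such a subgroup and finitely many elements. So there are $\gamma_1,\dots,\gamma_N\in H$ and an open subgroup $K$ such that every closed subgroup meeting all the $K\gamma_a$ contains $H$. Now use i).

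iii) Let $O\subset\T(C)$ be non-empty and open. Its image in $\cFl(C)$ is open, so it contains a point $y$ which is Zariski generic over $\overline F$. Choose a point of $O$ over $y$, with first coordinate $x$.

Every non-zero $\Q_p$-linear form on $\mathfrak g$ is $\mathrm{Tr}_{F/\Q_p}\circ\lambda$ for a non-zero $F$-linear form $\lambda$, and it induces $\lambda$ on $\mathfrak g\otimes_FC$. The form $\lambda$ does not vanish on $\mathfrak n_y$, because $y$ is generic and the conjugates of $\mathfrak n_y$ span $\mathfrak g\otimes_FC$.

The tangent directions of the lines through $\pi(x)$ form an orbit of the stabilizer of $\pi(x)$. This orbit is irreducible and spans $T_{\pi(x)}\Fl$. Keeping $x$ fixed and staying in $O$, we choose $B$ so that the direction $v$ of $X_1(B)$ is generic over a finitely generated extension of $F$ over which this orbit and $\theta_x$ are defined. Then $\lambda(\theta_x(v))\neq0$ for all $\lambda\ne0$. Over a small disc in $V_\tau$, the torsor $\pi$ reduces to a compact subgroup of $\Mon_G(\tau)$. By (c), the Lie algebra of this subgroup is $\mathfrak g$.
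\end{proof}

Let $W$ be a finite \'etale covering of $M_K$. We say that $\tau=(x,B,\check B)\in\T(C)$ is \emph{good for $W$} if the line $L=X_1(B)$ lies in $\Fl^a$, $\Mon_G(\tau)=G$, and $\pi_0(W|_L)\to\pi_0(W)$ is bijective. In this case the curve $L_K=M_K|_L$ is connected.

\begin{prop}\label{prop:good}
The points which are good for $W$ are dense in $\T(C)$.
\end{prop}

\begin{proof}
Let $O\subset\T(C)$ be non-empty and open. By Lemmas \ref{lem:generic} and \ref{lem:mon} iii), it contains a point $\tau$ for which $L\subset\Fl^a$ and $\Mon_G(\tau)$ is open. We argue as in \cite{dJ}. If $\Mon_G(\tau)$ were compact, the component of $x$ in each $M_{K'}|_L$ would be finite \'etale over $L\cong\PP^1$. It would then have degree one, and $\Mon_G(\tau)$ would be trivial. Since every proper open subgroup of $G$ is compact \cite{Pr}, we get $\Mon_G(\tau)=G$. By Lemma \ref{lem:mon} ii), we may shrink $O$ so that the first two conditions hold throughout $O$.

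For $\tau\in O$ the set $\pi_0(W|_L)$ is finite. Choose $\tau$ for which it is smallest. The map $\pi_0(W|_L)\to\pi_0(W)$ is surjective because $\Fl^a$ is connected. We show that it is injective.

Fix a reductive model of $\bJ_C$ over $\mathcal O_C$, and let $\mathcal U\subset\bJ_C^{\mathrm{an}}$ be the open congruence subgroup of a small radius $\varepsilon$. The action map $\mathcal U\times L\to\mathcal UL$ is smooth and surjective onto an open subset of $\Fl^a$. Its geometric fibers are connected. Indeed, the fiber over $z$ maps onto the disc of points of $L$ congruent to $z$, with open polydiscs as fibers.

Let $T$ be the pull-back of $W$ to $\mathcal U\times L$, viewed as a family of curves over $\mathcal U$. Let $W_x$ be the finite fiber of $W$ over the image of $x$ in $M_K$. For small $\varepsilon$, each $w\in W_x$ extends to a section $\sigma_w$ of $T$ over $\mathcal U\times\{\pi(x)\}$. By Lemma \ref{lem:mon} ii), $M_K|_{gL}$ is connected for every geometric point $g$ of $\mathcal U$. So the open sets $T^{\sigma_w}$ of Lemma \ref{lem:open} cover $T$.

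Each $g\in\mathcal U(C)$ defines a partition of $W_x$ by the components of $T_g$. For small $\varepsilon$, this partition is at least as coarse as the one for $g=1$, by Lemma \ref{lem:open}. By minimality the two partitions are equal. A non-empty open subset of $T$ has a $C$-point, so $T^{\sigma_w}$ and $T^{\sigma_{w'}}$ are disjoint whenever $w$ and $w'$ lie in different components of $W|_L$. Thus distinct components of $W|_L$ lie in distinct components of $T$. As $T\to W|_{\mathcal UL}$ is open and surjective with connected fibers, they lie in distinct components of $W|_{\mathcal UL}$. Theorem \ref{thm:lefschetz}, with $k=1$ and $N\subset\mathcal UL$, completes the proof.
\end{proof}

In particular every locally constant function on $M$ is $G$-invariant, hence constant. This recovers the known connectedness of $M$.

The lines in $\cFl$ need not lie in $\cFl^a$, since $J$ may be compact. For them we use a weaker statement.

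\begin{prop}\label{prop:lines}
Let $T$ be a finite \'etale covering of $\cFl^a$ which is split over $\check V_\tau$ for all $\tau$ in a dense subset of $\T(C)$. Then $T$ is split.
\end{prop}

\begin{proof}
By Lemma \ref{lem:open}, the condition that two distinct points over $\check\pi(x)$ are connected in $T|_{\check V_\tau}$ is open on $\check B$. So for every line $\check L$, defined over any complete algebraically closed extension of $C$, the covering $T$ is split over each component of $\check L\cap\cFl^a$.

The big cell of $\cFl$ is a vector group, because $\mu$ is minuscule. The directions of lines span it. We may therefore identify it with $\mathbb A^d$ so that every affine line parallel to a coordinate axis is open in a line of $\cFl$. By Lemma \ref{lem:dim}, it suffices to prove the following by induction on $m$.
\begin{quote}
Let $Z\subset\mathbb A^m$ be a closed subset on which $\delta<m$. A finite \'etale covering $T$ of $\mathbb A^m\setminus Z$ is split if it is split on the components of all geometric lines parallel to the axes.
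\end{quote}

The case $m=0$ is trivial. Let $q\colon\mathbb A^m\to\mathbb A^{m-1}$ forget the last coordinate $z_m$. Enlarge $C$ by an element $a$ whose residue class is transcendental, and put $H=\{z_m=a\}$. Over the new field we have $\delta<m-1$ on $Z\cap H$. By induction, $T$ is split over $H\setminus Z$. By Lemma \ref{lem:open} ii) and the hypothesis, $T$ is then split over the open set $O$ of points which are connected to $H\setminus Z$ inside their fiber of $q|_{\mathbb A^m\setminus Z}$.

Let $z$ be a point with $\delta(z)=m$. Then $\delta(q(z))=m-1$, so the point of $H$ over $q(z)$ is not in $Z$. On the intersection of $Z$ with the geometric fiber over $q(z)$, the function $\delta$ relative to the field of that fiber is zero. The complement of this intersection in the fiber is connected by Lemma \ref{lem:dim}. Hence $z\in O$. So $\delta<m$ outside $O$, and Lemma \ref{lem:dim} gives $\pi_0(T|_O)=\pi_0(T)$. Thus $T$ is split.
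\end{proof}

\begin{cor}\label{cor:generate}
The groups $\Mon_J(\tau)$, for $\tau\in\T(C)$, generate $J$.
\end{cor}

\begin{proof}
They generate a normal subgroup $H$, which is open by Lemma \ref{lem:mon} iii). It has finite index, since $J$ is either compact or simple modulo its finite center. The covering $H\backslash M\to\cFl^a$ is connected, and it is split by Proposition \ref{prop:lines}.
\end{proof}

\subsection{The action of $J$ on coverings}

\begin{prop}\label{prop:J}
Let $Q$ be a finite group of order prime to $p$, and $Y$ a connected $Q$-torsor over $M_K$. Then $j^*Y\cong Y$ for every $j\in J$. The $Q$-equivariant automorphisms of $Y$ lifting elements of $J$ form a topological central extension $\widetilde J$ of $J$ by the center of $Q$, and $\widetilde J$ acts continuously on $Y$.
\end{prop}

\begin{proof}
Let $S\subset J$ be the stabilizer of the isomorphism class of $Y$. For $j\in J$, let $W_j$ be the finite \'etale covering $\mathrm{Isom}_Q(Y,j^*Y)$ of $M_K$. We first show:
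\begin{equation}\label{eq:key}
\text{if $\tau$ is good for $W_j$ and $\Mon_J(\tau)$ meets $Sj$, then $j\in S$.}
\end{equation}
Take $j'\in\Mon_J(\tau)\cap Sj$. Since $r\ge2$, Proposition \ref{prop:product} gives a map
\[
m\colon L_K\times\check\pi^{-1}(\check V_\tau)\longrightarrow M_K.
\]
The restrictions of $m^*Y$ to $L_K\times\{x\}$ and $L_K\times\{j'x\}$ are $Y|_{L_K}$ and $(j'^*Y)|_{L_K}$. They are isomorphic by Lemma \ref{lem:rigid} i). As $j'^*Y\cong j^*Y$, the covering $W_j|_L$ has a component of degree one over $L_K$. By goodness, it is the restriction of a component of $W_j$. That component is a section, which proves \eqref{eq:key}.

By Lemma \ref{lem:mon}, there are an open subgroup $J_0$ and a non-empty open subset of $\T(C)$ on which $\Mon_J(\tau)\supset J_0$. For each $j\in J_0$, this subset contains a point good for $W_j$. So $J_0\subset S$, and $S$ is open.

Now let $j\in\Mon_J(\tau)$ for an arbitrary $\tau\in\T(C)$. By Lemma \ref{lem:mon} i), $\Mon_J(\tau')$ meets $Sj$ for all $\tau'$ near $\tau$. Some such $\tau'$ is good for $W_j$, so $j\in S$. Corollary \ref{cor:generate} gives $S=J$.

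It remains to define the topology. Exhaust $M_K$ by connected compact analytic domains $D$ over which $Y$ is connected. A small compact open subgroup of $J$ stabilizes $D$. The two pull-backs of $Y$ by the action and the projection agree over $\{1\}\times D$. By \cite[Proposition 11.23]{Sch}, a smaller open subgroup $J_D$ therefore acts continuously on $Y|_D$, and this action is unique after shrinking $J_D$. Both $Y$ and $Y|_D$ have the center of $Q$ as automorphism group. Since $S=J$, the action extends uniquely to a splitting $J_D\to\widetilde J$. The splittings for different $D$ agree on open subgroups, and they define the required topology.
\end{proof}

\subsection{The metaplectic extension}

\begin{prop}\label{prop:meta}
Let $\widetilde G$ be a non-split topological central extension of $G$ by $\Z/\ell\Z$. Then the $G$-torsor $\pi\colon M\to\Fl^a$ does not lift to a $\widetilde G$-torsor.
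\end{prop}

\begin{proof}
The obstruction to lifting a $G$-torsor over a space $X$ lies in $H^2(X,\Z/\ell\Z)$. We find a line in $\Fl^a$ on which it is non-zero.

The highest root $\alpha$, for a Borel pair defined over $F$, gives a subgroup $\SL_2\subset\bG^{\der}$ over $F$. The restriction of $\widetilde G$ to $\SL_2(F)$ is non-split (\cite{Mo}, \cite{De}; see also \cite[Theorem 9.5]{PRg}). It is given by a tame symbol, so it splits over $\SL_2(\mathcal O_F)$ \cite{Mo}.

Let $\xi$ be a uniformizer of $\BdR^+$. Let $\Xi'\subset(\BdR^+)^2$ be the sublattice of colength one defined by a point of $\PP^1(C)\setminus\PP^1(F)$. The corresponding vector bundle is $\mathcal O(-1/2)$. The lattices strictly between $\Xi'$ and $\xi^{-1}\Xi'$ form a projective line $P$, and all of them define the trivial bundle. This line is the Gross-Hopkins period space of height two. The $\SL_2(F)$-torsor over it is a connected component of the Lubin-Tate space at infinite level \cite{dJ}.

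Suppose that this torsor lifts to the central extension. Dividing the lift by $\SL_2(\mathcal O_F)$ gives a $\Z/\ell\Z$-torsor over the open disc, which is trivial. So each component of the lift maps isomorphically onto the original torsor, and the stabilizer of a component splits the extension. This is a contradiction. Hence the obstruction on $P$ is non-zero.

Regard $P$ as a family of $\bG$-lattices through $\Xi_1$. The root $\alpha$ is long and pairs to $1$ with the dominant representatives of $\mu$ and $\mu^{-1}$. So the stabilizer of $\Xi'$ in $\SL_2(\BdR)$ fixes a lattice $y_0\in\cFl(C)$, and it reduces to a long root subgroup $\SL_2$ in the reductive quotient of the stabilizer of $y_0$. Its orbit $P$ is therefore a line in the flag variety of lattices which have the same position as $\Xi_1$ relative to $y_0$.

The point $y_0$ need not lie in $\cFl^a$, so we move it. Choose an affinoid perfectoid space $S$ which is a profinite \'etale covering of a neighborhood of $1$ in $(\bG^{\der}_C)^{\mathrm{an}}$, and a point $s_0\in S(C)$ over $1$. Lift the tautological element to $g\in\bG^{\der}(\BdR^+(S))$ with $g(s_0)=1$. Consider the family $gP$ over $S\times\PP^1$. The locus of trivial bundles is open and $\PP^1$ is proper. So, after shrinking $S$ around $s_0$, the family defines a $G$-torsor, and its obstruction in $H^2(\PP^1,\Z/\ell\Z)$ is constant on $S$.

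The points $g(s)y_0$ with $s\in S(C)$ fill an open subset of $\cFl(C)$. By (b), one of them equals $\check\pi(x)$ for some $x\in M(C)$. Then $x$ carries $g(s)P$, together with its $G$-torsor, to a line in $\Fl^a$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Y$ be a $Q$-torsor over $M_K$. Its monodromy groups over the $M_{K'}$ stabilize as $K'$ shrinks. Replacing $K$ and $Q$ by subgroups, we may assume that $Y$ is connected over every $M_{K'}$. We must show that $Q$ is trivial. If it is not, we may replace it by a simple quotient.

Let $Y_\infty$ be the pull-back of $Y$ to $M$. It is a non-trivial torsor. Indeed, $K$ acts continuously on the finite set of its sections, so a section would descend to a finite level. Let $\widetilde J$ be as in Proposition \ref{prop:J}.

\smallskip
\emph{Suppose that $Q$ is non-abelian.} Then $\widetilde J=J$, so $Y_\infty=\check\pi^*T$ for a $Q$-torsor $T$ over $\cFl^a$. Let $\tau$ be good for $Y$. The $J$-equivariant torsor $m^*Y$ descends to $L_K\times\check V_\tau$. Its restriction to $L_K\times\{\check\pi(x)\}$ is $Y|_{L_K}$, which is connected. Its restriction to $\{x\}\times\check V_\tau$ is $T|_{\check V_\tau}$, which is therefore trivial by Lemma \ref{lem:rigid} ii). By Propositions \ref{prop:good} and \ref{prop:lines}, $T$ is trivial. This is a contradiction.

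\smallskip
\emph{Suppose that $Q=\Z/\ell\Z$.} We write torsors additively. Let $\gamma\in G$. The diagonal action of $\widetilde J$ on $\gamma^*Y_\infty-Y_\infty$ factors through $J$. So this torsor equals $\check\pi^*T_\gamma$ for a torsor $T_\gamma$ over $\cFl^a$.

Let $\tau$ be good for $Y$. In the same way, the torsor $m^*Y-\mathrm{pr}_2^*Y_\infty$ over $L_K\times\check\pi^{-1}(\check V_\tau)$ descends to $L_K\times\check V_\tau$. It is trivial on $\{x\}\times\check V_\tau$, and it equals $T_\gamma$ on $\{\gamma x\}\times\check V_\tau$. Since $L_K$ is connected, Lemma \ref{lem:rigid} i), with $A=\check V_\tau$, shows that $T_\gamma|_{\check V_\tau}$ is trivial. By Propositions \ref{prop:good} and \ref{prop:lines}, $T_\gamma$ is trivial.

Thus every $\gamma\in G$ lifts to $Y_\infty$, and the lifts form a central extension $\widetilde G$ of $G$ by $Q$. The descent of $Y_\infty$ to $M_K$ splits it over $K$. Splittings over pro-$p$ subgroups are unique, so this makes $\widetilde G$ a topological extension. The map $Y_\infty\to\Fl^a$ is a $\widetilde G$-torsor lifting $\pi$. By Proposition \ref{prop:meta}, $\widetilde G$ is split.

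Hence, for small $K'$, the torsor $Y|_{M_{K'}}$ is pulled back from a $Q$-torsor over $\Fl^a$. The latter is trivial on every line contained in $\Fl^a$. This contradicts the existence of a point which is good for the connected covering $Y|_{M_{K'}}$.
\end{proof}

\section{Applications}\label{sec:app}
\subsection{The fundamental group and the first cohomology}
For a profinite group $\Pi$, let $\Pi^{(p')}$ be its maximal quotient of order prime to $p$.

\begin{cor}\label{cor:pi1}
Assume that $r\ge2$. Then the tower induces an isomorphism of finite groups
\[
\pi_1^{\mathrm{alg}}(M_K)^{(p')}\cong K^{(p')},
\]
and $H^1(M_K,\Lambda)=\Hom_{\mathrm{cont}}(K,\Lambda)$. If $K$ is a pro-$p$ group, then $H_c^{2d-1}(M_K,\Lambda)=0$, and $\mathrm{Pic}(M_K)$ has no torsion of order prime to $p$.
\end{cor}

\begin{proof}
The map $\pi_1^{\mathrm{alg}}(M_K)\to K$ is surjective since all $M_{K'}$ are connected. By Theorem \ref{thm:main}, every finite quotient of order prime to $p$ factors through it. The remaining assertions follow from Poincar\'e duality and the Kummer sequence.
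\end{proof}

\subsection{Cohomology in higher degrees}

\begin{thm}\label{thm:coh}
Assume that $2\le i+1\le\min\{r,2c/3\}$. Then $J$ acts trivially on $H_c^{2d-i}(M_K,\Lambda)$. If $K$ is a pro-$p$ group, this module is finite.
\end{thm}

\begin{proof}
The module $H_c^{2d-i}(M_K,\Lambda)$ is a smooth representation of $J$, and $H^i(M_K,\Lambda)$ is its dual. The smooth vectors of the dual separate points. So it suffices to show that $J$ fixes every class $e\in H^i(M_K,\Lambda)$ which is fixed by an open pro-$p$ subgroup $H$. Such a class comes from the stack $[H\backslash M_K]$.

Let $\mathcal I$ be the sheaf on $\Fl^a$ attached, by the torsor $\pi$, to the smooth induction $\mathrm{Ind}_K^G\Lambda$. The classifying map $[H\backslash\Fl^a]\to[*/G]$ is cohomologically smooth, since its fiber is the smooth analytic space $H\backslash M$. By smooth base change \cite[Proposition 23.16]{Sch}, $\mathcal I$ descends to the derived direct image of $\Lambda$ under $[H\backslash M_K]\to[H\backslash\Fl^a]$. Hence $e$ is the image of a class $\tilde e$ under the $J$-equivariant map
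\[
H^i(\Fl^a,\mathcal I)\longrightarrow H^i(M_K,\Lambda).
\]

Let $\tau\in\T(C)$ be such that $X=X_i(B)$ lies in $\Fl^a$. These points are dense by Lemma \ref{lem:generic}. Dividing the map of Proposition \ref{prop:product} by $G$, we obtain
\[
\overline m\colon X\times\check\pi^{-1}(\check V_\tau)\longrightarrow\Fl^a,
\qquad\overline m^*\mathcal I=\mathrm{pr}_1^*(\mathcal I|_X).
\]
By proper base change, $\overline m^*\tilde e$ defines a locally constant function on $\check\pi^{-1}(\check V_\tau)$ with values in $H^i(X,\mathcal I)$. Its value at $jx$ is $(j^*\tilde e)|_X$. So for $j\in\Mon_J(\tau)$, the class $j^*\tilde e-\tilde e$ vanishes on $X$, and hence on a neighborhood $N$ of $X$. Then $j^*e-e$ vanishes on $M_K|_N$. By Theorem \ref{thm:lefschetz} with $k=i$ and Poincar\'e duality, $j^*e=e$.

The stabilizer of $e$ is open. By Lemma \ref{lem:mon} i), it therefore contains $\Mon_J(\tau)$ for every $\tau\in\T(C)$. It equals $J$ by Corollary \ref{cor:generate}.

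Finally let $K$ be a pro-$p$ group. Then $M_K$ is a connected component of the local Shimura variety at a pro-$p$ level. The compactly supported cohomology of the latter is finitely generated over $\bJ(F)$. This is the general form of the finiteness theorem of \cite{Mi}; it follows from \cite[Theorem IX.3.1]{FS} and the noetherian property proved in \cite{DHKM}. So $H_c^{2d-i}(M_K,\Lambda)$ is finitely generated over the stabilizer of the component. This stabilizer is an extension of a compact group by $J$. As $J$ acts trivially, the module is finite.
\end{proof}

\end{document}
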